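\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\Q}{{\bf Q}}
\newcommand{\K}{{\bf K}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\SL}{{\bf SL}}
\newcommand{\Pl}{{\bf P}^1}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Discriminants of low-lying geodesics]{Discriminants of low-lying periodic geodesics and of thin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Choose a random periodic geodesic of the modular surface among those with partial quotients at most $A$. We prove that for every $A\geq 3$ its conductor has the same limit law as in the unconstrained case; in particular, 42\% of these geodesics are fundamental. A limit law also holds in every finitely generated subgroup of $\SL(2,\Z)$ of critical exponent greater than $2/3$. For $A=2$, the smallest possible value, we show that there are exponentially many fundamental geodesics. Bourgain and Kontorovich had obtained lower bounds, with the loss of a power, for sufficiently large $A$.
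\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random low-lying geodesics}

Let $\Gamma=\SL(2,\Z)$. A periodic geodesic of $\Gamma\backslash\mathbb{H}^2$ is \emph{fundamental} when its discriminant is that of a quadratic field. Maucourant \cite{Mau} found the limit law of the conductor of a random element of $\Gamma$, and pointed out that the problem is much harder for the thin sets of matrices that describe geodesics confined to a compact set. This article treats the thin case.

For $a\geq1$ put $g_a=\mat a110$. Let $\Gamma_A\subset\Gamma$ be the semigroup of products $g_{a_1}\cdots g_{a_{2n}}$ with $n\geq0$ and all $a_j\leq A$. Such a product fixes the continued fraction $[\overline{a_1,\dots,a_{2n}}]$, and the $a_j$ are called the partial quotients of the associated geodesic. Bounding them amounts to keeping the geodesic out of the cusp. Throughout, $\Lambda$ is one of the following:
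\begin{itemize}
\item a semigroup $\Gamma_A$ with $A\geq2$, in which case $\delta=\delta_A$ is the Hausdorff dimension of the set of numbers with partial quotients at most $A$;
\item a finitely generated subgroup of $\Gamma$, with or without parabolic elements, of critical exponent $\delta>1/2$.
\end{itemize}
The sequence $\delta_A$ increases to $1$, and $\delta_2=0.5312\ldots$, $\delta_3=0.7056\ldots$, see \cite{Jen,JP}. With $\|.\|$ the Frobenius norm, the ball
$$\Lambda_T=\{\gamma\in\Lambda\,:\,\|\gamma\|\leq T\}$$
has $\asymp T^{2\delta}$ elements \cite{Hen,LP}. We write $\PP_T$ for its uniform probability.

If $\gamma$ is hyperbolic, let $\epsilon_\gamma$ be its eigenvalue of modulus greater than $1$, and let $\epsilon_\K$ be the fundamental unit of $\K=\Q(\epsilon_\gamma)$. We begin with an extension of \cite[Theorem 1]{Mau}.

\begin{thm}\label{units}
There is $\eta>0$ such that
$$\PP_T\left(|\Tr(\gamma)|>2,\ |\epsilon_\gamma|=\epsilon_\K\right)=1-O(T^{-\eta}).$$
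\end{thm}

\subsection{Discriminants}

We keep the notation of \cite{Mau}. The discriminant $\Delta_\gamma$ of the geodesic attached to $\gamma=\mat abcd$ is that of the ring $\mathcal{O}_\gamma=\Q[\gamma]\cap M(2,\Z)$. If $u_\gamma,f_\gamma$ are the indexes of the two inclusions $\Z[\gamma]\subset\mathcal{O}_\gamma\subset\mathcal{O}_\K$, then $u_\gamma=\gcd(c,d-a,b)$ and
$$D(\gamma):=\Tr(\gamma)^2-4=u_\gamma^2\Delta_\gamma=u_\gamma^2f_\gamma^2\Delta_\K.$$
The following is the main result of the paper.

\begin{thm}\label{main}
Assume that $\delta>2/3$. There is $\eta>0$ such that for all $K,T\geq2$,
\begin{equation}\label{tail}
\PP_T\left(p^2\mid D(\gamma)\text{ for some prime }p>K\right)\ll K^{-1}+T^{-\eta}.
\end{equation}
Moreover there are numbers $q^\Lambda_{n,m}\geq0$, of sum $1$, such that for all $n,m\geq1$,
$$\lim_{T\to+\infty}\PP_T(u_\gamma=n,\,f_\gamma=m)=q^\Lambda_{n,m}.$$
\end{thm}

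The limit is given by (\ref{qnm}) below, and depends only on the closure $\hat\Lambda$ of $\Lambda$ in $\SL(2,\hat\Z)$. For $\Gamma_A$ this closure is the whole group, so the limit is the law computed in \cite{Mau}.

\begin{cor}\label{cor42}
Let $\Lambda=\Gamma_A$ with $A\geq3$. Then 42\% of the elements of $\Lambda$ have a fundamental discriminant:
$$\lim_{T\to+\infty}\PP_T(\Delta_\gamma=\Delta_\K)=\frac{75}{112}\prod_{p>2}\left(1-\frac{2p}{p^3-1}\right)\simeq0.427.$$
Furthermore,
$$\lim_{T\to+\infty}\PP_T(D(\gamma)\text{ is square-free})=\frac13\prod_{p>2}\left(1-\frac{2(p^2+p-1)}{p^2(p^2-1)}\right)\simeq0.187.$$
These limits, and the limit law of $(u_\gamma,f_\gamma)$, also hold for the primitive periodic geodesics with partial quotients at most $A$, ordered by length.
\end{cor}

Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} asked whether some compact set contains infinitely many fundamental geodesics. Bourgain and Kontorovich \cite{BK2} answered this by showing that for each $\eta>0$ there is an $A$ such that more than $T^{2\delta_A-\eta}$ elements of $\Gamma_A$ of norm at most $T$ have $D(\gamma)$ square-free. Their argument needs $\delta_A$ close to $1$ and does not give a positive proportion. For the whole modular surface ordered by length, see Raulf \cite{Rau} and Hashimoto \cite{Has}.

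\subsection{Symmetric periods}

The value $A=1$ allows a single geodesic, so only $A=2$ remains. There we can sieve among the geodesics whose period is symmetric.

\begin{thm}\label{onetwo}
For large $T$, there are $\gg T^{\delta_2}$ primitive periodic geodesics of length at most $2\log T$ whose discriminant is square-free and whose partial quotients are all equal to $1$ or $2$.
\end{thm}

A geodesic is \emph{reciprocal} if it is unchanged by reversing time. Fundamental reciprocal geodesics with bounded partial quotients were constructed in \cite{BK3}, again for large $A$.

\begin{thm}\label{reciprocal}
Let $A\geq3$. For large $T$, there are $\gg T^{\delta_A}$ primitive reciprocal geodesics of length at most $2\log T$ whose discriminant is square-free and whose partial quotients are at most $A$.
\end{thm}

This is a positive proportion of them, because a reciprocal geodesic is determined by one half of its palindromic period.

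\subsection{Class numbers}

A discriminant $t^2-4$ with $t\leq T$ has class number $O(T^{1+\epsilon})$. The next statement counts the classes that stay low. Letting $A$ tend to infinity gives back the main theorem of \cite{BK2}.

\begin{cor}\label{classes}
Let $A\geq3$ and $\epsilon>0$. For large $T$, there are at least $T^{\delta_A-\epsilon}$ integers $t\leq T$ such that $t^2-4$ is square-free and at least $T^{2\delta_A-1-\epsilon}$ geodesics of discriminant $t^2-4$ have partial quotients at most $A$.
\end{cor}

\subsection{Concluding remarks}

In (\ref{tail}), expansion controls the primes up to a tiny power of $T$. For $\Lambda=\Gamma$, the remaining primes are dealt with by counting traces \cite{Mau}. In a thin set, this comparison with $\Gamma$ costs a factor $T^{2-2\delta}$, and we avoid it in two ways.

For $p<T^{\delta/2}$, the condition $p^2\mid D(\gamma)$ is detected by a single character of $\SL(2,\Z/p^2\Z)$. We cut $\gamma$ into three factors. On average over $p$, the outer factors cost nothing, because an integer has few large prime divisors. Any spectral gap for the middle factor, however small, is then enough. For $p>T^{1-\delta}$, we show that the trace avoids every set of substantially fewer than $T^\delta$ integers. The two ranges meet when $\delta>2/3$. We do not prove the limit law for $1/2<\delta\leq2/3$, in particular for $\Gamma_2$.

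Several ingredients are borrowed. Replacing a ball by a product of balls is the device of \cite{BK2}. Playing a trace against a count of matrices goes back to Sarnak and Xue \cite{SX}, and counting coincidences on average over the modulus is the principle of Gallagher's larger sieve \cite{Gal}. Lemma \ref{twotraces} is a relative of Linnik's basic lemma, see \cite{ELMV2}. The factorization of discriminants of symmetric periods is classical, and Mercat \cite{Mer} used related identities to construct bounded continued fractions in a given field.

\subsection{Plan of the paper}

Section \ref{inputs} states the three properties of $\Lambda$ that we need. Section \ref{sparse} shows that traces avoid sparse sets, and proves Theorem \ref{units}. In section \ref{proofmain}, Theorem \ref{main} is reduced to an estimate for primes of medium size, which is proved in section \ref{medium}. Section \ref{symmetric} contains the proofs of Theorems \ref{onetwo} and \ref{reciprocal}, and section \ref{classnumber} that of Corollary \ref{classes}. The three properties are checked for semigroups in Appendix \ref{appS} and for groups in Appendix \ref{appG}. Appendix \ref{appL} treats the ordering by length.

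\section{Equidistribution and spectral gap}\label{inputs}

The letters $c,C,\eta$ denote positive constants that may change from line to line. Like the implied constants, they may depend on $\Lambda$ and on the small parameters $\epsilon,\kappa$. When $\Lambda$ is a group we assume that $-I_2\in\Lambda$, which affects none of our statements.

The closure $\hat\Lambda$ is an open subgroup of $\SL(2,\hat\Z)$ by strong approximation \cite{MVW}. Let $\mu_\Lambda$ be its Haar probability. Put
$$G_p=\SL(2,\Z/p^2\Z)/\{\pm I_2\}.$$
A finitely supported function $\omega\geq0$ on $\Lambda$ is viewed as a measure, and for a representation $\pi$ we write $\pi(\omega)=\sum_g\omega(g)\pi(g)$.

The next three propositions are deduced from known results in the appendices.

\begin{prop}\label{equid}
For every clopen set $E\subset\SL(2,\hat\Z)$, we have $\PP_T(\gamma\in E)\to\mu_\Lambda(E)$. If $\Lambda=\Gamma_A$, then $\hat\Lambda=\SL(2,\hat\Z)$.
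\end{prop}

\begin{prop}\label{cut}
Let $\epsilon>0$, and let $T=X_1\cdots X_k$ with $k\in\{2,3\}$ and $X_j\geq1$. All but $O(T^{2\delta-\eta})$ elements of $\Lambda_T$ are products $\gamma_1\cdots\gamma_k$ with $\gamma_j\in\Lambda$ and $\|\gamma_j\|\leq T^\epsilon X_j$. If $\Lambda=\Gamma_A$, every element of $\Lambda_T$ is such a product with $\|\gamma_j\|\leq CX_j$.
\end{prop}

\begin{prop}\label{gap}
There are $\theta\in(0,1)$ and, for each $Y\geq2$, a measure $\omega_Y$ on $\Lambda_{Y^C}$ with the following properties.
\begin{enumerate}
\item We have $\omega_Y(g)\geq1$ for all $g\in\Lambda_Y$.
\item Its total mass is $O(Y^{2\delta}\log Y)$, and is $O(Y^{2\delta})$ if $\Lambda$ is a group.
\item For every large prime $p$ and every unitary representation $\pi$ of $G_p$ without nonzero invariant vectors, the operator norm of $\pi(\omega_Y)$ is $O(Y^{2\delta-\theta})$, uniformly in $p$ and $\pi$.
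\end{enumerate}
\end{prop}

It is important that $p$ may be much larger than $Y$ in the last property. When $p$ is small, we get the following.

\begin{cor}\label{smallmod}
Let $p$ be a large prime and $E\subset G_p$. If $Y,T\geq p^{6/\theta}$, then
$$\omega_Y(g\in E)\ll\frac{|E|}{|G_p|}Y^{2\delta}\log Y,\qquad\PP_T(\gamma\in E)\ll\frac{|E|}{|G_p|}\log p.$$
\end{cor}

\begin{proof}
Split the regular representation of $G_p$ into the constants and their orthogonal. Each class of $G_p$ then has $\omega_Y$-measure $\omega_Y(\Lambda)/|G_p|+O(Y^{2\delta-\theta})$. As $|G_p|\leq p^6\leq Y^\theta$, the first bound follows. For a group it holds without the logarithm, and $Y=T$ gives the second bound. For $\Gamma_A$, take $Y=p^{6/\theta}$, write $\gamma=g\beta$ with $g\in\Lambda_{CY}$ and $\beta\in\Lambda_{CT/Y}$, and apply the first bound to $E\beta^{-1}$ for each $\beta$.
\end{proof}

\section{Traces avoid sparse sets}\label{sparse}

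In this section we use only $\delta>1/2$. The idea is that two traces $\Tr(g\beta)$ and $\Tr(g'\beta)$ almost determine $\beta$, so each of them must take about $T^\delta$ values.

\subsection{Two counting lemmata}

\begin{lem}\label{parabolic}
For $X\geq2$, there are $O(X^2\log^2X)$ pairs $\alpha,\alpha'\in\Gamma$ of norm at most $X$ with $D(\alpha^{-1}\alpha')=0$.
\end{lem}

\begin{proof}
For a column vector $w$, let $w^\perp$ be the row $(-w_2,w_1)$. The condition means that $\alpha'=\pm\alpha(I_2+kww^\perp)$ with $k\in\Z$ and $w\in\Z^2$ primitive. The value $k=0$ gives $O(X^2)$ pairs.

Let $k\neq0$ and $w'=\alpha w$. Then $|k||w||w'|=\|\alpha'\mp\alpha\|\leq2X$. For given $w,w'$, the matrices $\alpha\in\Gamma$ with $\alpha w=w'$ form an arithmetic progression of step $w'w^\perp$. So there are $O(X/(|w||w'|))$ choices for $\alpha$, and as many for $k$. It remains to sum $X^2|w|^{-2}|w'|^{-2}$ over nonzero vectors $w,w'$ of length at most $2X$.
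\end{proof}

\begin{lem}\label{twotraces}
Let $h\in\Gamma$ with $\|h\|\leq T$ and $D(h)\neq0$, and let $x,y\in\Z$. There are $O_\epsilon(T^\epsilon)$ matrices $\gamma\in\Gamma$ with $\|\gamma\|\leq T$, $\Tr(\gamma)=x$ and $\Tr(h\gamma)=y$.
\end{lem}

\begin{proof}
The integer $D=D(h)$ is not a square, so $\Q[h]$ is a quadratic field. The matrix $H=2h-\Tr(h)I_2$ satisfies $H^2=DI_2$. Write
$$\gamma=\gamma_++\gamma_-,\qquad\gamma_\pm=\tfrac12\left(\gamma\pm H\gamma H^{-1}\right).$$
Then $\gamma_+\in\Q[h]$, while $\gamma_-$ anticommutes with $H$, and $2D\gamma_-$ has integer entries.

A matrix anticommuting with $H$ has trace zero. Hence $\Tr(\gamma_+)=x$ and $\Tr(h\gamma_+)=y$, and these equations determine $\gamma_+$. For the same reason
$$1=\det\gamma_++\det\gamma_-+\Tr(\gamma_+)\Tr(\gamma_-)-\Tr(\gamma_+\gamma_-)=\det\gamma_++\det\gamma_-,$$
so $\det\gamma_-$ is determined as well. If it vanishes then $\gamma_-=0$, because $\ker\gamma_-$ is stable under $H$ and $H$ preserves no rational line.

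Otherwise fix one solution $\gamma^0$. Any solution $\gamma$ is determined by $\xi=4D^2\gamma_-\gamma_-^0$. This integer matrix commutes with $H$, so it is an algebraic integer of $\Q[h]$. Its norm is nonzero and independent of $\gamma$, and its two conjugates are $O(T^C)$. By the divisor bound there are $O(T^{\epsilon/2})$ ideals of that norm, and each has $O(\log T)$ generators of that size.
\end{proof}

\subsection{Sparse sets}

\begin{prop}\label{spread}
Let $0<\kappa<\delta$. There is $\eta>0$ such that for every set $B\subset\Z$ with $|B|\ll T^{\delta-\kappa}$,
$$\PP_T(\Tr(\gamma)\in B)\ll T^{-\eta}.$$
\end{prop}

\begin{proof}
Let $\epsilon>0$ be small, $Y=T^{\kappa/2}$ and $Z=T^{1+2\epsilon}/Y$. For $\beta\in\Lambda_Z$, let $r(\beta)$ be the number of $g\in\Lambda_Y$ with $\Tr(g\beta)\in B$. By Proposition \ref{cut}, it suffices to show that $\sum_\beta r(\beta)\ll T^{2\delta-\eta}$.

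The sum $\sum_\beta r(\beta)^2$ counts triples $(g,g',\beta)$. By Lemma \ref{parabolic}, those with $D(g'g^{-1})=0$ number $O(Z^{2\delta}Y^2\log^2Y)$. For any other pair $(g,g')$, choose the two traces in $B$ and apply Lemma \ref{twotraces} to $\gamma=g\beta$ and $h=g'g^{-1}$. This leaves $O(|B|^2T^\epsilon)$ values of $\beta$. By the Cauchy--Schwarz inequality,
\begin{align*}
\Big(\sum_\beta r(\beta)\Big)^2&\ll Z^{2\delta}\left(Z^{2\delta}Y^2\log^2Y+Y^{4\delta}|B|^2T^\epsilon\right)\\
&\ll T^{4\delta(1+2\epsilon)}\left(T^{-\kappa(2\delta-1)}\log^2T+T^{\epsilon-\kappa}\right).
\end{align*}
Since $2\delta>1$, this is enough when $\epsilon$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{units}}

Let $\gamma\in\Lambda_T$ be hyperbolic with $|\epsilon_\gamma|\neq\epsilon_\K$. Then $|\epsilon_\gamma|=\epsilon_\K^k\leq T$ with $2\leq k\ll\log T$. A quadratic unit greater than $1$ is determined by its trace and its norm $\pm1$, so there are $O(T^{1/k})$ possibilities for $\epsilon_\K$. Summing over $k$, we see that $\Tr(\gamma)$ lies in a set of $O(T^{1/2})$ integers. Add $0,\pm1,\pm2$ to this set and apply Proposition \ref{spread}. \qed

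\section{Proof of Theorem \ref{main}}\label{proofmain}

\subsection{The three ranges}

Assume $\delta>2/3$, and fix $\kappa$ with $0<\kappa\leq\min(\theta/6,(3\delta-2)/4)$. Then $1-\delta+\kappa\leq\delta/2-\kappa$, so the following ranges cover all primes $p>K$. In proving (\ref{tail}) we may assume that $K$ and $T$ are large, and, by Theorem \ref{units}, that $\gamma$ is hyperbolic.

\begin{enumerate}
\item \emph{Small primes, $K<p\leq T^\kappa$.} The condition $p^2\mid D(\gamma)$ has density $O(p^{-2})$ in $G_p$, by \cite[Section 7]{Mau}. By Corollary \ref{smallmod}, these primes contribute
$$\ll\sum_{p>K}\frac{\log p}{p^2}\ll\frac1K.$$

\item \emph{Medium primes, $T^\kappa<p\leq T^{\delta/2-\kappa}$.} They contribute $O(T^{-\eta})$, by Proposition \ref{mediumprop} below applied to $O(\log T)$ dyadic intervals.

\item \emph{Large primes, $p>T^{1-\delta+\kappa}$.} If $p^2\mid D(\gamma)$, then $p^2$ divides one of the nonzero integers $\Tr(\gamma)\pm2$. The number of possible traces is thus $\ll\sum_pT/p^2\ll T^{\delta-\kappa}$. By Proposition \ref{spread}, the contribution is $O(T^{-\eta})$.
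\end{enumerate}
This proves (\ref{tail}).

\subsection{The limit law}

We use the local analysis of \cite[Sections 5--7 and Appendix A]{Mau}. For each $p$ there are disjoint, clopen, conjugation invariant sets $E_{p,j,k}\subset\SL(2,\Z_p)$ such that a hyperbolic $\gamma\in\Gamma$ lies in $E_{p,j,k}$ exactly when $v_p(u_\gamma)=j$ and $v_p(f_\gamma)=k$. The sets $\prod_pE_{p,v_p(n),v_p(m)}$, for $n,m\geq1$, cover $\SL(2,\hat\Z)$ up to a Haar null set. Since $\hat\Lambda$ is open, the numbers
\begin{equation}\label{qnm}
q^\Lambda_{n,m}=\mu_\Lambda\Big(\prod_pE_{p,v_p(n),v_p(m)}\Big)
\end{equation}
have sum $1$.

Fix $n,m$ and $K>nm$. Let $E_K$ be the clopen set defined by the conditions $\gamma\in E_{p,v_p(n),v_p(m)}$ for $p\leq K$. If $p\mid u_\gamma f_\gamma$ then $p^2\mid D(\gamma)$, so (\ref{tail}) gives
$$\PP_T(u_\gamma=n,\,f_\gamma=m)=\PP_T(\gamma\in E_K)+O(K^{-1}+T^{-\eta}).$$
Let $T\to+\infty$ using Proposition \ref{equid}, and then let $K\to+\infty$. As $\mu_\Lambda(E_K)$ decreases to $q^\Lambda_{n,m}$, Theorem \ref{main} follows. \qed

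For $\Lambda=\Gamma_A$, the law (\ref{qnm}) is that of \cite{Mau}, where the first product of Corollary \ref{cor42} is computed. Next, $D(\gamma)$ is square-free if and only if $\Tr(\gamma)$ is odd and $\gamma\in E_{p,0,0}$ for all odd $p$. The trace is odd for two of the six elements of $\SL(2,\Z/2\Z)$, and $E_{p,0,0}$ has measure $1-\frac{2(p^2+p-1)}{p^2(p^2-1)}$ by \cite[Section 7]{Mau}. The same truncation at $K$ gives the second product. The assertion on lengths is proved in Appendix \ref{appL}.

\section{Medium prime factors}\label{medium}

\subsection{A character that detects squares}

Let $p$ be odd. The group $G_p$ acts transitively on $\Pl(\Z/p^2\Z)$. Let $\pi_p$ be its representation on the functions orthogonal to those that factor through $\Pl(\Z/p\Z)$. It has no nonzero invariant vector. Its character $\chi_p(\gamma)$ is the number of fixed points of $\gamma$ in $\Pl(\Z/p^2\Z)$, minus the number in $\Pl(\Z/p\Z)$.

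\begin{lem}\label{character}
For every $\gamma\in\Gamma$,
\begin{align}
p\,\one_{p^2\mid D(\gamma)}&\leq\chi_p(\gamma)+\one_{p\mid D(\gamma)}+2p\,\one_{\gamma\equiv\pm I_2\,(p)},\label{lower}\\
\chi_p(\gamma)&\leq p\,\one_{p^2\mid D(\gamma)}+p^2\,\one_{\gamma\equiv\pm I_2\,(p^2)}.\label{upper}
\end{align}
\end{lem}

\begin{proof}
The fixed points of $\gamma=\mat abcd$ are the zeros of the form $Q=cx^2+(d-a)xy-by^2$, of discriminant $D=D(\gamma)$. This form is divisible by $p^k$ exactly when $\gamma\equiv\pm I_2$ mod $p^k$. There are four cases.
\begin{itemize}
\item If $p\nmid D$, each zero mod $p$ is simple and has a unique lift. So $\chi_p(\gamma)=0$.
\item If $p\mid D$ and $p\nmid Q$, then $Q=a'x^2+b'y^2$ in a suitable basis of $\Z_p^2$, with $a'$ a unit and $v_p(b')=v_p(D)$. The only zero mod $p$ is $[0:1]$. Its $p$ lifts are all zeros if $p^2\mid D$, and none is a zero otherwise. So $\chi_p(\gamma)$ is $p-1$ or $-1$ accordingly.
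\item If $p$ divides $Q$ exactly once, then $p^2\mid D$. There are $p+1$ zeros mod $p$, and $0$, $p$ or $2p$ zeros mod $p^2$. So $-p-1\leq\chi_p(\gamma)\leq p-1$.
\item If $p^2\mid Q$, then $p^2\mid D$ and $\chi_p(\gamma)=p^2-1$.
\end{itemize}
Both inequalities hold in each case.
\end{proof}

\subsection{The average over $p$}

From now on $\delta>2/3$, the number $P$ is large, and sums over $p$ run over the primes in $(P,2P]$. Put
$$X=P^{1/\delta},\qquad M_p=\sum_{\alpha\in\Lambda_X}\pi_p(\alpha),$$
so that $P\leq X\leq P^{3/2}$. We write $\|.\|_{\mathrm{HS}}$ for the Hilbert--Schmidt norm.

\begin{lem}\label{HS}
We have $\displaystyle\sum_p\frac1p\|M_p\|_{\mathrm{HS}}^2\ll X^{4\delta}$.
\end{lem}

\begin{proof}
We have $\|M_p\|^2_{\mathrm{HS}}=\sum_{\alpha,\alpha'}\chi_p(\alpha^{-1}\alpha')$. By (\ref{upper}), the sum to be bounded is at most
$$\sum_{\alpha,\alpha'\in\Lambda_X}\sum_p\left(\one_{p^2\mid D(\alpha^{-1}\alpha')}+p\,\one_{\alpha'\equiv\pm\alpha\,(p^2)}\right).$$
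If $D(\alpha^{-1}\alpha')\neq0$, this integer is $O(P^6)$, so it has $O(1)$ prime factors greater than $P$. The pairs with $D(\alpha^{-1}\alpha')=0$ are counted by Lemma \ref{parabolic}. Finally, $\alpha'\equiv\pm\alpha$ mod $p^2$ forces $\alpha'=\pm\alpha$, because $2X<p^2$. The total is
$$\ll X^{4\delta}+PX^2\log^2X+P^2X^{2\delta}.$$
As $P=X^\delta$ and $\delta+2<4\delta$, the lemma follows.
\end{proof}

\begin{lem}\label{class}
For $P<p\leq2P$, a residue class mod $p$ contains $O((X/P)^2X^\epsilon)$ elements of $\Gamma$ of norm at most $X$.
\end{lem}

\begin{proof}
There are $O((X/P)^2)$ choices for the diagonal entries $a,d$. If $ad\neq1$, the equation $bc=ad-1$ leaves $O(X^\epsilon)$ choices for $b,c$. If $ad=1$, then $a=d=\pm1$ and $bc=0$, which gives $O(X/P)$ matrices.
\end{proof}

\subsection{Conclusion}

\begin{prop}\label{mediumprop}
There is $\eta>0$ such that, uniformly for $T^\kappa\leq P\leq T^{\delta/2-\kappa}$,
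$$\PP_T\left(p^2\mid D(\gamma)\text{ for some prime }p\in(P,2P]\right)\ll T^{-\eta}.$$
\end{prop}

\begin{proof}
Let $0<\epsilon<\kappa$ and $Y=T^{1+3\epsilon}/X^2$. Then $X,Y\geq T^\kappa$. Let $\nu$ be the image of the measure $\one_{\Lambda_X}\otimes\omega_Y\otimes\one_{\Lambda_X}$ under $(\alpha,g,\beta)\mapsto\alpha g\beta$. It is supported in $\Lambda_{T^C}$ and has mass $O(V\log T)$, where
$$V=X^{4\delta}Y^{2\delta}=T^{2\delta(1+3\epsilon)}.$$
By Proposition \ref{cut}, we have $\nu(\gamma)\geq1$ for all but $O(T^{2\delta-\eta})$ elements of $\Lambda_T$. It is therefore enough to bound $\sum_p\nu(p^2\mid D(\gamma))$. By (\ref{lower}), this is at most $S_1+S_2+2S_3$, where
$$S_1=\sum_p\frac1p\Tr\pi_p(\nu),\qquad S_2=\sum_p\frac1p\,\nu\big(p\mid D(\gamma)\big),$$
$$S_3=\sum_p\nu(\gamma\equiv\pm I_2\bmod p).$$

We have $\pi_p(\nu)=M_p\,\pi_p(\omega_Y)\,M_p$. The trace of this product is at most $\|M_p\|_{\mathrm{HS}}^2$ times the operator norm of $\pi_p(\omega_Y)$. Proposition \ref{gap} and Lemma \ref{HS} give
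$$S_1\ll VY^{-\theta}.$$

In $S_2$, a nonzero $D(\gamma)$ has $O(1)$ prime factors greater than $P$. So the terms with $D(\gamma)\neq0$ contribute $O(VP^{-1}\log T)$. The other terms contribute $O(\nu(D(\gamma)=0))$. Choose a prime $\ell$ between $Y^{\theta/6}/2$ and $Y^{\theta/6}$. For fixed $\alpha,\beta$, the condition $\ell^2\mid D(\alpha g\beta)$ confines $g$ to a subset of $G_\ell$ of density $O(\ell^{-2})$. By Corollary \ref{smallmod}, $\nu(D(\gamma)=0)\ll V\ell^{-2}\log T$. Hence
$$S_2\ll V\left(P^{-1}+Y^{-\theta/3}\right)\log T.$$

In $S_3$, fix $p,g,\beta$ and count $\alpha$ by Lemma \ref{class}:
$$S_3\ll P\cdot(X/P)^2X^\epsilon\cdot X^{2\delta}Y^{2\delta}\log T=VX^{2-3\delta+\epsilon}\log T.$$

For small $\epsilon$, each of the three bounds saves over $V$ a power of $T$ that does not depend on $\epsilon$. So they are all $O(T^{2\delta-\eta})$ once $\epsilon$ is small enough.
\end{proof}

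\section{Geodesics with a symmetric period}\label{symmetric}

In this section $\Lambda=\Gamma_A$, with $A\geq2$. This semigroup is stable under transposition. Its elements have nonnegative entries, and the top left entry is the largest. When the period of $\gamma$ is symmetric, $D(\gamma)$ factors into linear forms in the matrix $M$ of a half period. Such forms can be sieved much further than the trace.

\subsection{Square factors of linear forms}

We consider the forms $F(M)={}^tw\,Mv$, where the column vectors $v,w\in\mathcal{O}^2$ are of one of two kinds:
\begin{itemize}
\item[(a)] $\mathcal{O}=\Z$ and $v,w\in\{(1,0),(1,2)\}$;
\item[(b)] $\mathcal{O}=\Z[i]$, $v=(1,i)$ and $w=(1,\pm i)$.
\end{itemize}
For an odd prime $p$, the ring $\mathcal{O}$ has at most three ideals $\fq$ of index $p^2$. Put $w^*=(-w_2,w_1)$. Then $F(M)=\det(Mv,w^*)$, so $F(M)\in\fq$ if and only if $M[v]=[w^*]$ in $\Pl(\mathcal{O}/\fq)$.

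Let $\Omega_\fq$ be the $G_p$-orbit of $[v]$. If $\mathcal{O}/\fq\simeq\Z/p^2\Z$, it is the whole projective line. If $\fq=p\Z[i]$, the stabilizer of $[v]$ in $\SL(2,\Z/p\Z)$ is the group of rotations, of order $p\pm1$. In all cases $|\Omega_\fq|\geq p^2-p$. So the condition $F(M)\in\fq$ has density $O(p^{-2})$ in $G_p$.

\begin{prop}\label{linear}
Let $\kappa>0$. The proportion of $M\in\Lambda_X$ such that $F(M)$ lies in an ideal of index $p^2$, for some prime $K<p\leq X^{\delta-\kappa}$, is $O(K^{-1}+X^{-\eta})$.
\end{prop}

\begin{proof}
The primes $p\leq X^{\theta/6}$ contribute $O(K^{-1})$, by Corollary \ref{smallmod}. Consider next the $O(P)$ ideals $\fq$ with $p\in(P,2P]$ and $[w^*]\in\Omega_\fq$, where $X^{\theta/6}\leq P\leq X^{\delta-\kappa}$. By Proposition \ref{cut}, we have $\Lambda_X\subset\Lambda_Z\Lambda_Y\Lambda_Z$ with
$$Z=CP^{1/(2\delta)},\qquad Y=CXP^{-1/\delta}\geq X^\kappa.$$
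Define two functions on $\Omega_\fq$ by
$$\varphi_\fq=\sum_{\beta\in\Lambda_Z}\one_{\beta[v]},\qquad\varphi'_\fq=\sum_{\alpha\in\Lambda_Z}\one_{\alpha^{-1}[w^*]}.$$
Let $\pi$ be the permutation representation on $\ell^2(\Omega_\fq)$. The number of $M\in\Lambda_X$ with $F(M)\in\fq$ is at most $\langle\pi(\omega_Y)\varphi_\fq,\varphi'_\fq\rangle$. Separating the constant functions and using Proposition \ref{gap}, we see that this is
\begin{equation}\label{coefficient}
\ll P^{-2}Z^{4\delta}Y^{2\delta}\log Y+Y^{2\delta-\theta}\|\varphi_\fq\|_2\|\varphi'_\fq\|_2.
\end{equation}

Now $\|\varphi_\fq\|_2^2$ is the number of pairs $\beta,\beta'\in\Lambda_Z$ with $\det(\beta v,\beta'v)\in\fq$. A nonzero determinant is $O(P^2)$, so it lies in $O(1)$ of our ideals.

We claim that for each $\beta$ the determinant vanishes for $O(1)$ values of $\beta'$. In case (b), $\beta^{-1}\beta'$ must be one of the four integer rotations. In case (a), the vectors $\beta v,\beta'v$ are primitive and nonnegative, hence equal. Then $\beta'-\beta=k(\beta v)v^\perp$ with $k\in\Z$, and $k$ is bounded because $\|\beta\|,\|\beta'\|\leq2|\beta v|$. This proves the claim, and so
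$$\sum_\fq\|\varphi_\fq\|_2^2\ll Z^{4\delta}+PZ^{2\delta}\ll Z^{4\delta}.$$
The same bound holds for $\varphi'_\fq$, since $\alpha^{-1}w^*=({}^t\alpha\,w)^*$. By the Cauchy--Schwarz inequality, the sum of (\ref{coefficient}) over $\fq$ is $\ll X^{2\delta}(P^{-1}\log X+Y^{-\theta})$. Summing over dyadic values of $P$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{onetwo}}

Take $A=2$. To $M=\mat abcd\in\Lambda$ we attach
$$\gamma=g_1Mg_1\,{}^tM=\mat{a'}{b'}{c'}{d'}\in\Lambda.$$
The four forms of kind (a) are
$$F_1=a,\quad F_2=a+2b,\quad F_3=a+2c,\quad F_4=a+2b+2c+4d.$$
Multiplying out and using $ad-bc=1$, we find
\begin{gather}
\Tr(\gamma)+2=F_1F_4,\qquad\Tr(\gamma)-2=F_2F_3,\label{factor}\\
c'=a'-d'=F_1F_2,\qquad4b'=F_3F_4-F_1F_2.\label{content}
\end{gather}

Call $M$ \emph{good} if $a$ is odd and the four $F_j$ are square-free. In that case $\Delta_\gamma$ is square-free. Indeed, $F_1F_4$ and $F_2F_3$ are odd and differ by $4$, so they are coprime. If $p^2$ divides $D(\gamma)=F_1F_2F_3F_4$, then $p$ divides both $F_1$ and $F_4$, or both $F_2$ and $F_3$, and $v_p(D(\gamma))=2$. In either case (\ref{content}) shows that $p\mid u_\gamma$, so $p\nmid\Delta_\gamma$.

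We now show that a positive proportion of $\Lambda_X$ is good. Impose that $a$ is odd, and that $p^2\nmid F_j$ for all $j$ and all odd $p\leq K$. By Proposition \ref{equid}, the limiting density of these conditions is a product of local factors. Each factor is $1-O(p^{-2})$, and it is positive because $M=I_2$ gives the values $1,1,1,5$. So the density is bounded below independently of $K$.

Moreover $0<F_j\ll X$, so $p^2\mid F_j$ implies $p\ll X^{1/2}$. As $\delta_2>1/2$, Proposition \ref{linear} covers all the remaining primes. Taking $K$ large and then $c$ small, we obtain $\gg X^{2\delta_2}$ good matrices with $cX\leq\|M\|\leq X$.

Each of them gives a primitive geodesic, the one with the same axis as $\gamma$. Its discriminant is $\Delta_\gamma$, since the ring $\mathcal{O}_\gamma$ depends only on the axis. Its length is at most $2\log\|\gamma\|\leq2\log(3X^2)$.

Finally, a given geodesic arises from $O(1)$ matrices $M$. It determines its two-sided sequence of partial quotients up to a shift. This sequence has at most two centres of symmetry modulo its least period. The word $M$ is read off starting next to such a centre, and only $O(1)$ initial segments of a given sequence have norm in $[cX,X]$. Taking $X=\sqrt{T/3}$ proves the theorem. \qed

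\subsection{Proof of Theorem \ref{reciprocal}}

Now $\delta>2/3$, and we attach to $M$ the matrix $\gamma=M\,{}^tM\in\Lambda$. Being symmetric, it is conjugate to its inverse by $\mat0{-1}10$, so its geodesic is reciprocal. The forms of kind (b) are $z_\pm=(a\pm d)+i(b\mp c)$, and
$$\Tr(\gamma)\pm2=|z_\pm|^2.$$
Suppose that $\Tr(\gamma)$ is odd. Then these two integers are odd and coprime. So $D(\gamma)$ is square-free unless $z_+$ or $z_-$ lies in an ideal of index $p^2$ for some odd $p$.

As before, the conditions at the primes $p\leq K$ have a density bounded below independently of $K$. The local factors are positive because $M=\mat1101$ gives $D(\gamma)=5$. The primes $K<p\leq X^{\delta-\kappa}$ are covered by Proposition \ref{linear}.

An ideal of index $p^2$ in $\Z[i]$ is a square lattice, so it has $O(X^2/p^2)$ nonzero elements of modulus at most $2X$. The primes $p>X^{\delta-\kappa}$ therefore exclude $O(X^{2-\delta+\kappa})$ values of $z_\pm$. Each value determines $|z_\mp|^2$, and so comes from $O(X^\epsilon)$ matrices $M$. As $2-\delta<2\delta$, this is negligible for small $\kappa$ and $\epsilon$.

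Thus $D(\gamma)$ is square-free for $\gg X^{2\delta}$ matrices $M\in\Lambda_X$. We pass from matrices to geodesics as in the previous proof, with $X=\sqrt T$. \qed

\section{Class numbers}\label{classnumber}

We prove Corollary \ref{classes}. Elements of $\Lambda_{T/2}$ have their trace in $[2,T]$. Let $B$ be the set of $t$ such that $t^2-4$ is square-free and at least $cT^{2\delta-1}$ elements of $\Lambda_{T/2}$ have trace $t$. The other values of $t$ with $t^2-4$ square-free account for at most $cT^{2\delta}$ matrices. For small $c$, Corollary \ref{cor42} thus gives $\PP_{T/2}(\Tr(\gamma)\in B)\gg1$. By Proposition \ref{spread}, this forces $|B|\geq T^{\delta-\epsilon}$ for large $T$.

A matrix of trace $t\in B$ has discriminant $t^2-4$. Two elements of $\Gamma_A$ with the same trace and the same oriented geodesic are cyclic permutations of one word, of length $O(\log T)$. So each $t\in B$ gives $\gg T^{2\delta-1}/\log T$ geodesics. \qed

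\appendix

\section{The semigroups $\Gamma_A$}\label{appS}

Put $U=\mat1101$ and $L=\mat1011$. The semigroup $\Gamma_A$ is freely generated by the set $W$ of matrices $g_ag_b=U^aL^b$ with $a,b\leq A$. We call these matrices letters, and write $W^n$ for the set of words of $n$ letters.

\subsection{Cutting}

Looking at top left entries gives
$$\tfrac14\|g\|\|h\|\leq\|gh\|\leq\|g\|\|h\|\qquad(g,h\in\Gamma_A),$$
and $2^n\leq\|g\|\leq C^n$ for $g\in W^n$, $n\geq1$. To prove Proposition \ref{cut}, let $\gamma_1$ be the shortest prefix of $\gamma$ of norm at least $X_1$, or $\gamma$ itself if there is none. If $k=3$, cut the rest of the word in the same way.

\subsection{Spectral gap}

The argument is a variant of the decoupling of Bourgain, Kontorovich and Magee \cite{BKM}.

Each letter maps $J=[1,A+1]$ into itself, with derivative at most $1/4$. For $g=\mat abcd\in\Gamma_A$ and $x\in J$, we have $g'(x)=(cx+d)^{-2}\asymp\|g\|^{-2}$. By Ruelle's theorem and Bowen's formula for $\delta$ (see \cite{PP,JP}), there is a positive Lipschitz function $\psi$ on $J$ with $\sum_{f\in W}f'(x)^\delta\psi(fx)=\psi(x)$. Put
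$$m_g(x)=g'(x)^\delta\psi(gx)/\psi(x).$$
Then $\sum_{g\in W^n}m_g=1$ and $m_g\asymp\|g\|^{-2\delta}$, and the functions $\log m_g$ are uniformly Lipschitz.

Let $\pi$ be a unitary representation of some $\SL(2,\Z/N\Z)$ without nonzero invariant vectors. For a Lipschitz function $\varphi$ from $J$ to the space of $\pi$, define
$$\mathcal{L}^n\varphi(x)=\sum_{g\in W^n}m_g(x)\,\pi(g)^{-1}\varphi(gx).$$
By the chain rule, these are the powers of one operator $\mathcal{L}$. The properties of $m_g$ give
\begin{equation}\label{LY}
\Lip(\mathcal{L}^n\varphi)\leq C\|\varphi\|_\infty+4^{-n}\Lip(\varphi).
\end{equation}

The quotients $f_1f_2^{-1}$ of letters include $U$ and $ULU^{-1}$, which generate $\Gamma$. Selberg's theorem \cite{Sel} implies that the Cayley graphs of the groups $\SL(2,\Z/N\Z)$ for these generators are expanders. So for every vector $v$, two of the vectors $\pi(f)^{-1}v$, $f\in W$, are at distance at least $c|v|$, with $c$ independent of $N$ and $\pi$. An average of these vectors, with weights bounded below, therefore has norm at most $(1-c)|v|$.

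Write $g=hf$ with $h\in W^{n-1}$ and $f\in W$. For fixed $h$, the weights $m_{hf}(x)$ are comparable to one another, and $\varphi(hfx)=\varphi(hx)+O(4^{-n}\Lip(\varphi))$. Applying the last remark to $v=\pi(h)^{-1}\varphi(hx)$ and summing over $h$, we get
\begin{equation}\label{contract}
\|\mathcal{L}^n\varphi\|_\infty\leq(1-c)\|\varphi\|_\infty+C4^{-n}\Lip(\varphi),
\end{equation}
with constants independent of $n\geq1$.

By (\ref{LY}) and (\ref{contract}), a fixed large power of $\mathcal{L}$ contracts the norm $\|\varphi\|_\infty+\frac c{2C}\Lip(\varphi)$ by the factor $1-c/2$. We apply this to constant functions and take adjoints. Uniformly in $N$ and $\pi$, we obtain the operator norm bound
\begin{equation}\label{decay}
\Big\|\sum_{g\in W^n}m_g(1)\pi(g)\Big\|_{\mathrm{op}}\ll e^{-cn}.
\end{equation}

Choose $c_1\in(0,1)$ so small that only $O(Y^\delta)$ words have fewer than $c_1\log Y$ letters, and put $\omega_Y=1$ on these words. Put $\omega_Y(g)=CY^{2\delta}m_g(1)$ for $g\in W^n$ with $c_1\log Y\leq n\leq\log_2Y$, and $\omega_Y=0$ elsewhere. For large $C$, this measure has the three properties of Proposition \ref{gap}, the last one by (\ref{decay}).

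\subsection{Equidistribution}\label{appequid}

Fix $N$ and put $G=\SL(2,\Z/N\Z)$. Let $\Sigma$ be the subshift of sequences $y=(f_j,\xi_j)_{j\geq0}$ in $W\times G$ with $\xi_{j+1}=\xi_jf_j$, and let $\sigma$ be the shift. By (\ref{decay}), the set $W^n$ maps onto $G$ for all large $n$. So $\Sigma$ is mixing, and $\hat\Lambda=\SL(2,\hat\Z)$. Put
$$x(y)=\lim_nf_0\cdots f_n(1),\qquad r(y)=-\log f_0'(x(\sigma y)).$$
The function $r$ is positive and H\"older. Its sums over periodic orbits are the lengths $2\log\epsilon_g$ of the nontrivial $g\in\Gamma_A$ congruent to $I_2$ mod $N$.

These lengths do not lie in a discrete subgroup of $\R$. To see this, take two such elements $g,h$ that do not commute, and let $s_1,s_2$ be the diagonal entries of $h$ in an eigenbasis of $g$. Then $\Tr(g^nh)=s_1\epsilon_g^n+s_2\epsilon_g^{-n}$, so $\epsilon_{g^nh}/\epsilon_g^n\to s_1>0$. Discreteness would make this ratio eventually constant, and so would give $s_1s_2=1$. Then $h$ would share an eigenvector with $g$, hence both eigenvectors by Galois conjugation, a contradiction.

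Lalley's renewal theorem \cite[Theorem 1]{Lal} therefore applies. For a nonzero H\"older function $\varphi\geq0$ on $\Sigma$ and for $z\in\Sigma$, it gives
$$\sum_{n\geq0}\ \sum_{\sigma^ny=z}\varphi(y)\,\one_{r(y)+\dots+r(\sigma^{n-1}y)\leq R}\sim c(\varphi)\,\psi(x(z))\,e^{\delta R}\qquad(R\to+\infty).$$
Here $\psi\circ x$ appears as the leading eigenfunction of the transfer operator of $-\delta r$. The right side does not depend on $\xi_0(z)$.

Fix words $\alpha,\beta\in W^k$ and a point $x\in x(\Sigma)$. Let $\varphi$ be the indicator of the sequences that begin with $\alpha$ and have $\xi_0=I_2$, and take $z$ with $x(z)=\beta x$. We find that the number of words $\gamma$ with prefix $\alpha$ and suffix $\beta$, lying in a given class of $G$ and satisfying $\gamma'(x)\geq e^{-R}$, is asymptotic to $c(\alpha,\beta)e^{\delta R}$. The constant is the same for every class.

Finally, for $\gamma=\mat abcd$,
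$$\|\gamma\|^2\gamma'(x)=\frac{(1+a^2/c^2)(1+d^2/c^2)}{(x+d/c)^2}+O(c^{-2}).$$
The prefix determines $a/c$, and the suffix determines $d/c$, up to $O(4^{-k})$. So any two classes of $G$ contain asymptotically the same number of elements of $\Lambda_T$, up to a factor $1+O(4^{-k})$. Letting $k\to+\infty$ proves Proposition \ref{equid}.

\section{Finitely generated groups}\label{appG}

Here $\Lambda$ is a group. We use the relation $\|\gamma\|^2=2\cosh d(i,\gamma i)$, and write $\Lambda(N)$ for the subgroup of elements congruent to $\pm I_2$ mod $N$. Since $\delta>1/2$, the bottom of the spectrum of the Laplacian on $\Lambda(N)\backslash\mathbb{H}^2$ is the simple eigenvalue $\delta(1-\delta)$. Its positive eigenfunction $\phi_0$ is $\Lambda$-invariant.

\subsection{Equidistribution}

By Lax and Phillips \cite{LP}, the number of $\gamma\in\Lambda(N)$ with $d(i,\gamma z)\leq R$ is asymptotic to $c_N\phi_0(i)\phi_0(z)e^{\delta R}$. Taking $z\in\Lambda i$, we see that all cosets of $\Lambda(N)$ have the same asymptotic count. Together with the symmetry $\gamma\mapsto-\gamma$, this proves Proposition \ref{equid}.

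\subsection{Cutting}

For $\gamma\in\Lambda_T$, cut the segment $[i,\gamma i]$ into $k$ pieces of lengths at most $2\log X_j$. If the segment stays within distance $\frac\epsilon2\log T$ of $\Lambda i$, we move the cutting points to nearby points of $\Lambda i$. For large $T$, this gives the required factorization.

It remains to count the other $\gamma$. The group $\Lambda$ is geometrically finite. So, outside finitely many $\Lambda$-orbits of disjoint horoballs that avoid $\Lambda i$, the convex hull of $\Lambda i$ lies within bounded distance of $\Lambda i$. The segment therefore crosses one of these horoballs along a length at least $\epsilon\log T-O(1)$.

The entry and exit points are within bounded distance of points $\alpha i$ and $\alpha\rho^ni$, where $\alpha\in\Lambda$ and $\rho$ belongs to a fixed finite set of parabolic elements of $\Lambda$. Thus $\gamma=\alpha\rho^n\beta$ with $|n|\gg T^{\epsilon/2}$ and $\|\alpha\|\,|n|\,\|\beta\|\ll T$. The number of such products is
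$$\ll\sum_{n\gg T^{\epsilon/2}}(T/n)^{2\delta}\log T\ll T^{2\delta-\epsilon(\delta-1/2)}\log T.$$
This proves Proposition \ref{cut}.

\subsection{Spectral gap}

By Bourgain and Varj\'u \cite[Theorem 1]{BV}, the Cayley graphs of the reductions of $\Lambda$ modulo all integers form a family of expanders. By \cite[Theorem 1.2]{BGS}, when $\delta>1/2$, expansion of a family of finite quotients is equivalent to a uniform gap above the bottom of the spectrum of the corresponding covers. So there is $s\in(1/2,\delta)$ such that, on the orthogonal of $\phi_0$ in $L^2(\Lambda(p^2)\backslash\mathbb{H}^2)$, the spectrum lies in $[s(1-s),+\infty)$ for all $p$.

Let $\mathcal{K}$ be the operator of integration over discs of radius $R=2\log Y+2$. By the usual bound for spherical functions, its norm on that orthogonal is $O(e^{sR})=O(Y^{2s})$. Let $B$ be the disc of radius $1$ around $i$, and let $\omega_Y(g)$ be the probability that a random point of $B$ and a random point of $gB$ are at distance at most $R$. This function equals $1$ on $\Lambda_Y$, is at most $1$, and is supported in $\Lambda_{CY}$.

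For large $p$ we have $\Lambda/\Lambda(p^2)=G_p$. To a function $\varphi$ on $G_p$, attach
$$\tilde\varphi=\sum_{g\in\Lambda/\pm I_2}\varphi(g)\one_{gB}\in L^2(\Lambda(p^2)\backslash\mathbb{H}^2).$$
The discs $gB$ have bounded overlap, so $\|\tilde\varphi\|_2\ll\|\varphi\|_2$. If $\varphi$ has sum zero, then $\tilde\varphi$ is orthogonal to $\phi_0$. Unfolding gives
$$\langle\mathcal{K}\tilde\varphi_1,\tilde\varphi_2\rangle=\frac{\mathrm{area}(B)^2}2\sum_{\xi\in G_p}\sum_{g\in\Lambda}\omega_Y(g)\,\varphi_1(\xi g)\overline{\varphi_2(\xi)}.$$
Hence $\omega_Y$ acts with norm $O(Y^{2s})$ on the functions of sum zero on $G_p$. This space contains every nontrivial irreducible representation, so Proposition \ref{gap} holds with $\theta=2(\delta-s)$.

\section{Enumeration by length}\label{appL}

We finish the proof of Corollary \ref{cor42}. The primitive oriented geodesics with partial quotients at most $A$ correspond to the primitive cyclic words in $W$. A nontrivial $\gamma\in\Gamma_A$ has $\epsilon_\gamma\asymp\|\gamma\|$ and has $\asymp\log\|\gamma\|$ letters. So there are $\asymp T^{2\delta}/\log T$ such geodesics of length at most $2\log T$.

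Only $O(T^\delta)$ of them are shorter than $\log T$. Each of the others gives $\gg\log T$ elements of $\Lambda_{CT}$ by cyclic permutation. Therefore (\ref{tail}) also holds for the uniform probability on these geodesics.

By section \ref{appequid}, the suspension flow of $\Sigma$ with roof function $r$ is weak mixing for every $N$. It is a Galois cover, with group $G=\SL(2,\Z/N\Z)$, of the flow whose closed orbits are our geodesics. In this situation the Chebotarev theorem of Parry and Pollicott \cite[Chapter 8]{PP} states that the closed orbits, ordered by length, fall into a conjugacy class $\mathcal{C}$ of $G$ with frequency $|\mathcal{C}|/|G|$. This is Proposition \ref{equid} for sets invariant under conjugation, which are the only ones used in section \ref{proofmain}. The argument of that section now applies unchanged. \qed

\end{document}
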